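\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=2cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\EL}{\mathcal{P}}
\renewcommand{\d}{\,\mathrm{d}}

\begin{document}

\title{Self-similar blow-up of wave maps into manifolds with conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the formation of singularities for wave maps into closed Riemannian manifolds without symmetries.
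If the target has conjugate points, then in every space dimension $n\geq7$ there is a smooth self-similar solution that breaks down in finite time.
The trace of this solution on the light cone is a curve in the target, namely a critical point of a third order spline energy.
Such a curve is obtained by constrained minimization and is then extended to a harmonic map on hyperbolic space which is smooth up to the boundary.
As applications, every metric on a closed non-aspherical manifold admits blow-up for $n\geq7$, and a Riemannian torus, or a closed manifold of nonnegative total scalar curvature, is globally regular in these dimensions if and only if it is flat.
\end{abstract}

\section{Introduction}\label{sec:intro}
A wave map from $\R^{1+n}$ into a closed Riemannian manifold $N$ is a solution of
\begin{equation}\label{eq:WM}
D_t\partial_tu=\sum_{i=1}^nD_i\partial_iu\,,
\end{equation}
where $D$ is the covariant derivative along $u$.
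We call $N$ \emph{globally regular in dimension $n$} if all smooth initial data which are constant and at rest outside a compact set lead to global smooth solutions.
It is a basic open problem to determine the globally regular targets.
In this paper we show that for $n\geq7$ a globally regular target has no conjugate points.
In these dimensions this solves the problem for all metrics on non-aspherical manifolds, for all metrics on tori, and for all metrics of nonnegative total scalar curvature.\medskip

In the energy-critical dimension $n=2$, Sterbenz and Tataru \cite{ST10} proved that blow-up requires a nonconstant harmonic two-sphere in $N$.
Colbrook \cite{Col26} recently proved the converse for targets of dimension two and three, and for a residual set of metrics on targets of higher dimension.
By finite speed of propagation his singular solutions carry over to all $n\geq3$.
They give no information on targets without harmonic spheres, and they leave out an exceptional set of metrics even when $N$ is simply connected.

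For $n\geq3$ the equation is supercritical, and the typical singularities are self-similar.
Shatah \cite{Sha88} constructed one for the round three-sphere.
Cazenave, Shatah, and Tahvildar-Zadeh \cite{CST98} treated a class of rotationally symmetric targets, among them negatively curved ones in dimension seven, and Germain \cite{Ger09} gave an existence criterion for rotationally symmetric targets with an equator.
Further examples are due to Bizo\'n and Biernat \cite{BB15}, Donninger and Glogi\'c \cite{DG19}, and Wei \cite{Wei26}.
All these constructions rely on a rotational symmetry of the target.\medskip

Here the symmetry is imposed on the domain only. We outline the argument.
A self-similar solution $u(t,x)=U(x/(1-t))$ corresponds to a harmonic map $U$ on hyperbolic space, realized as the unit ball with the Klein metric.
The initial data are smooth if $U$ is smooth on the \emph{closed} ball.
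Let $n=7$ and let $U$ be invariant under rotations of the first six variables.
Its boundary values then form a curve $w:\R\to N$, and the Taylor expansion of $U$ at the boundary meets an obstruction.
For a Euclidean target the obstruction vanishes if $(\partial_s^2-4)(\partial_s^2-16)\ddot w=0$, which is the Euler--Lagrange equation of $\int|\dddot w|^2+20|\ddot w|^2+64|\dot w|^2\d s$.
For a general target we find (Lemmas \ref{lem:variation} and \ref{lem:axial}) that it vanishes exactly for the critical points of
\[
\Sp[w]=\int_\R|D_sa|^2-\langle R(a,\dot w)\dot w,a\rangle+20|a|^2+64|\dot w|^2\d s\,,\qquad a=D_s\dot w\,.
\]
The obstruction and its variational nature are known in conformal geometry, from Graham, Jenne, Mason, and Sparling \cite{GJMS92} for functions and from B\'erard \cite{Ber13} for maps. We derive what is needed directly.

The first two terms of $\Sp$ are the index form of $w$ evaluated on its own acceleration.
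They can be made negative as soon as $N$ has conjugate points (Lemma \ref{lem:negative}).
The scaling identity for $\Sp$ eliminates precisely these terms.
What is left is the spline energy $\int|a|^2$ of Noakes, Heinzinger, and Paden \cite{NHP89} plus a positive multiple of the path energy.
Such a combination is coercive, a fact on which the existence theory for splines of Heeren, Rumpf, and Wirth \cite{HRW19} is built.
Minimizing it under the scaling constraint gives a nonconstant critical point of $\Sp$ (Theorem \ref{thm:spline}).
This curve defines a smooth unobstructed boundary map (Theorem \ref{thm:approximate}), which we fill in by a harmonic map that is smooth on the closed ball (Theorem \ref{thm:extension}).
The outcome is a necessary and sufficient condition for the existence of an invariant profile (Theorem \ref{thm:main}), and blow-up for every closed target with conjugate points (Theorem \ref{thm:blowup}).
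We do not treat the dimensions $n\leq6$, nor general non-flat targets without conjugate points.\medskip

Section \ref{sec:setting} introduces profiles and the energy $\Sp$.
Critical curves are constructed in Section \ref{sec:splines} and related to the expansion at the light cone in Section \ref{sec:cone}.
Section \ref{sec:extension} contains the construction of the profile, and Section \ref{sec:applications} the applications.

\section{Profiles and splines on a Riemannian manifold}\label{sec:setting}
Throughout, $N$ is a smooth closed connected Riemannian manifold of dimension $m$, isometrically embedded in $\R^\ell$ with second fundamental form $A$.
The curvature tensor is $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$.
We write $\B^n$ for the open unit ball and set
\[
\rho=1-|y|^2\,,\qquad h^{ij}=\delta^{ij}-y^iy^j\,.
\]

\begin{definition}[Profile]\label{def:profile}
A \emph{profile} is a map $U\in C^\infty(\overline{\B^n};N)$ with
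\[
\T(U):=h^{ij}D_i\partial_jU-2y^i\partial_iU=0\,.
\]
For $n=7$ we write $y=(y',y_7)$ and call a map \emph{invariant} if it is unchanged by the action of $O(6)$ on $y'$.
\end{definition}

By the chain rule, $U$ is a profile if and only if $U(x/(1-t))$ solves \eqref{eq:WM} for $|x|\leq1-t$, $t<1$.

\begin{remark}[Hyperbolic space]\label{rem:hyperbolic}
Let $\Hy$ be $\B^7$ with the Klein metric. Its inverse metric is $\rho h^{ij}$ and its volume element is $\rho^{-4}\d y$.
Its Laplacian is $\Delta_\Hy=\rho L$ with $L=h^{ij}\partial_i\partial_j-2y^i\partial_i$, and the tension field of a map $U$ is $\rho\T(U)$.
We shall use
\begin{equation}\label{eq:powers}
\Delta_\Hy\rho^\beta=\big(4\beta(\beta-3)-\beta(4\beta+2)\rho\big)\rho^\beta
\end{equation}
and the Poincar\'e inequality $9\int_\Hy\phi^2\leq\int_\Hy|\mathrm d\phi|^2$ for $\phi\in W^{1,2}(\Hy)$.
\end{remark}

\begin{definition}[Admissible curves and their energies]\label{def:energies}
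A curve $w\in W^{3,2}_{\mathrm{loc}}(\R;N)$ is \emph{admissible} if $\dot w$, $a=D_s\dot w$, and $D_sa$ are square integrable. We set
\[
\E_1[w]=\int_\R|\dot w|^2\d s\,,\qquad
\E_2[w]=\int_\R|a|^2\d s\,,\qquad
\E_3[w]=\int_\R|D_sa|^2-\langle R(a,\dot w)\dot w,a\rangle\d s\,,
\]
and $\Sp=\E_3+20\E_2+64\E_1$.
A \emph{critical spline} is a smooth admissible curve which is stationary for $\Sp$ under compactly supported variations.
\end{definition}

\begin{remark}[Development]\label{rem:development}
In a parallel orthonormal frame $e(s):\R^m\to T_{w(s)}N$ we have
\[
\dot w=ev\,,\qquad a=e\dot v\,,\qquad D_sa=e\ddot v
\]
with $v\in W^{2,2}(\R;\R^m)$.
Conversely, any such $v$ and any frame at one instant determine an admissible curve, since $e$ solves an ordinary differential equation $\dot e=\sum_iv^iH_i(e)$ on the compact frame bundle.
If $v_k\to v$ locally uniformly and $e_k(0)\to e(0)$, then $e_k\to e$ locally uniformly.
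The curvature term in $\E_3$ is bounded pointwise by $C|v|^2|\dot v|^2$.
\end{remark}

For a vector field $X$ along a smooth curve $w$ let
\begin{align*}
JX&=-D_s^2X-R(X,\dot w)\dot w\,,\\
Q(X)&=(\nabla_XR)(X,\dot w)\dot w+D_s\big(R(X,\dot w)X\big)+2R(X,\dot w)D_sX+R(X,D_sX)\dot w\,.
\end{align*}
If $W(\xi,s)$ is a smooth family with $W(0,\cdot)=w$ and $P=D_s\partial_sW$, then commuting covariant derivatives gives
\begin{equation}\label{eq:commute}
D_\xi P=-J(\partial_\xi W)\,,\qquad D_\xi^2P=-J(D_\xi\partial_\xi W)+Q(\partial_\xi W)\qquad\text{at }\xi=0\,.
\end{equation}

\begin{lemma}[First variation]\label{lem:variation}
Let $w_\eta$ be a smooth compactly supported variation of a smooth admissible curve $w$, with variation field $X$. Then
\[
\partial_\eta\Sp[w_\eta]\big|_{\eta=0}=-2\int_\R\langle\EL[w],X\rangle\d s\,,\qquad\text{where}\quad\EL[w]=(J+16)(J+4)a+\tfrac12Q(a)\,.
\]
\end{lemma}
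\begin{proof}
The variation of $\E_1$ is $-2\int\langle a,X\rangle$. By \eqref{eq:commute} and the symmetry of $J$, that of $\E_2$ is $-2\int\langle Ja,X\rangle$.

For $\E_3$ let $a_\eta$ be the acceleration of $w_\eta$ and put $W(\xi,\eta,s)=\exp_{w_\eta(s)}(\xi a_\eta(s))$.
Since $D_\xi\partial_\xi W=0$, the integrand of $\E_3[w_\eta]$ equals $\partial_\xi^2\frac12|\partial_sW|^2$ at $\xi=0$.
Let $I$ be a bounded interval containing the support of the variation in its interior, and let $Z=\partial_\eta W$. Then
\[
\partial_\eta\int_I\tfrac12|\partial_sW|^2\d s=-\int_I\langle P,Z\rangle\d s\,.
\]
We differentiate twice in $\xi$. At $\xi=\eta=0$ we have $P=a$, $D_\xi P=-Ja$, and $D_\xi^2P=Q(a)$.
Moreover $Z=X$, $D_\xi Z=D_\eta a_\eta=-JX$, and $D_\xi^2Z=R(a,X)a$, which is orthogonal to $a$.
Hence the variation of $\E_3$ is $-\int\big(\langle Q(a),X\rangle+2\langle Ja,JX\rangle\big)$.
Adding the three contributions proves the claim.
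\end{proof}

\begin{lemma}[Conjugate points]\label{lem:negative}
If $N$ has conjugate points, then $\E_3[w]<0$ for some admissible curve $w$.
\end{lemma}
\begin{proof}
Extend a geodesic slightly beyond a pair of conjugate points.
This gives a unit speed geodesic $\gamma:[0,b]\to N$ with a parallel frame $e$, $\dot\gamma=ev_0$, and a function $X\in C_c^\infty((0,b);\R^m)$ such that
\[
I:=\int_0^b|\dot X|^2-\langle R(eX,\dot\gamma)\dot\gamma,eX\rangle\d s<0\,.
\]
Develop $v(s)=v_0+\delta\int_0^sX$ from the frame $e(0)$.
By Remark \ref{rem:development} the interval $[0,b]$ contributes $\delta^2(I+o(1))$ to $\E_3$ as $\delta\to0$.
Fix $\delta$ so that this is negative.

Choose $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$, and extend $v$ by $\chi(s/T)v(0)$ for $s<0$ and by $\chi((s-b)/T)v(b)$ for $s>b$.
On these two pieces $\dot v$ is parallel to $v$, so the curvature term vanishes.
They contribute $O(T^{-3})$, and it suffices to take $T$ large.
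\end{proof}

\section{Existence of critical splines}\label{sec:splines}
For $\lambda>0$ let $w^\lambda(s)=w(\lambda s)$. Then $\E_j[w^\lambda]=\lambda^{2j-1}\E_j[w]$. We define
\[
\K[w]=\partial_\lambda\Sp[w^\lambda]\big|_{\lambda=1}=(5\E_3+60\E_2+64\E_1)[w]\,,\qquad
\G=\Sp-\tfrac15\K=8\E_2+\tfrac{256}5\E_1\,.
\]
Minimization under a scaling constraint, and the splitting argument below, follow the pattern of \cite{BL83,Lio84}.

\begin{theorem}[Existence of critical splines]\label{thm:spline}
If $\E_3$ is negative on some admissible curve, then there is a nonconstant critical spline.
\end{theorem}
\begin{proof}
Let $\mathcal C$ be the set of nonconstant admissible curves with $\K\leq0$, and let $\mu=\inf_{\mathcal C}\G$.
The set $\mathcal C$ is not empty, because $\E_3[w]<0$ implies $\K[w^\lambda]<0$ for large $\lambda$.
Every $w\in\mathcal C$ satisfies
\begin{equation}\label{eq:constraint}
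5\|\ddot v\|_{L^2}^2+60\|\dot v\|_{L^2}^2+64\|v\|_{L^2}^2\leq C\|v\|_{L^\infty}^2\|\dot v\|_{L^2}^2\,.
\end{equation}
Thus $\|v\|_{L^\infty}\geq c>0$ on $\mathcal C$.
Since $\G$ controls $\|v\|_{W^{1,2}}$ and hence $\|v\|_{L^\infty}$, \eqref{eq:constraint} also bounds $\|v\|_{W^{2,2}}$ in terms of $\G[w]$.

Let $w_k$ be a minimizing sequence, translated so that $|v_k(0)|\geq c/2$.
Along a subsequence, $v_k\to v$ weakly in $W^{2,2}(\R)$ and strongly in $C^1_{\mathrm{loc}}$, and $e_k\to e$ locally uniformly.
The limit curve $w$ is admissible and nonconstant, and $\G[w]\leq\mu$.
If a subscript denotes the domain of integration, then for bounded intervals $I$
\[
\G_I[w_k]\to\G_I[w]\,,\qquad\liminf_{k\to\infty}\K_I[w_k]\geq\K_I[w]\,.
\]

We claim that $\K[w]\leq0$.
Otherwise there are $\delta>0$ and $r_0\in\mathbb N$ such that $\K_{[-r,r]}[w]\geq2\delta$ and $\G_{[-r,r]}[w]\geq2\delta$ for all $r\geq r_0$.
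Given $M\in\mathbb N$, the pigeonhole principle yields an integer $r\in[r_0,r_0+M)$ and a subsequence along which the squared $W^{2,2}$ norm of $v_k$ on $\{r\leq|s|\leq r+1\}$ is at most $C/M$.
Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.
Let $w_k^\pm$ be the development of $\chi(\pm s-r)v_k(s)$ whose frame at $s=\pm(r+1)$ is that of $w_k$.
It agrees with $w_k$ for $\pm s\geq r+1$ and is constant for $\pm s\leq r$.
For $\mathcal F\in\{\K,\G\}$, large $M$, and then large $k$, we obtain
\[
\mathcal F[w_k^+]+\mathcal F[w_k^-]\leq\mathcal F[w_k]-\mathcal F_{[-r,r]}[w_k]+C/M\leq\mathcal F[w_k]-\delta\,.
\]
So one of the two curves has $\K<0$ and belongs to $\mathcal C$, while its value of $\G$ is at most $\G[w_k]-\delta<\mu$.
This contradiction proves the claim.

Hence $w$ is a minimizer.
Moreover $\K[w]=0$, since otherwise $w^\lambda$ would be a better competitor for $\lambda$ slightly less than $1$.

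Next let $w_\eta$ be a variation of $w$ by a smooth compactly supported function in a chart of $N$. We have
\[
\partial_\lambda\K[w^\lambda]\big|_{\lambda=1}=(5\K-120\E_2-256\E_1)[w]<0\,.
\]
So there is a $C^1$ function $\lambda(\eta)$ with $\lambda(0)=1$ such that $\K$ vanishes on $(w_\eta)^{\lambda(\eta)}$.
On these curves $\Sp=\G\geq\mu=\Sp[w]$.
Differentiating at $\eta=0$ gives $\partial_\eta\Sp[w_\eta]+\lambda'(0)\K[w]=0$, and therefore $w$ is stationary.

It remains to prove smoothness.
In a chart the integrand of $\Sp$ has the form $g_{ij}(w)Z^iZ^j+l(w,\dot w,\ddot w)$ with $Z=\dddot w+q(w,\dot w,\ddot w)$ and smooth $l$, $q$.
Its partial derivatives $L_j$ with respect to $w^{(j)}$ are locally integrable along $w$, and
\[
\partial_s^3L_3=\partial_s^2L_2-\partial_sL_1+L_0
\]
in the sense of distributions.
Thus $L_3=2g(w)Z$ is continuous, and $w\in C^3$.
If $w\in C^k$ with $k\geq3$, the same equation gives $L_3\in C^{k-2}$ and hence $w\in C^{k+1}$.
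\end{proof}

\begin{lemma}[Exponential decay]\label{lem:decay}
A critical spline has limits $p_\pm$ as $s\to\pm\infty$. In charts around these points, $|\partial_s^j(w-p_\pm)|\leq Ce^{-3|s|/2}$ for $0\leq j\leq6$ and large $\pm s$.
\end{lemma}
\begin{proof}
In a parallel frame the equation $\EL[w]=0$ reads
\[
(\partial_s^2-4)(\partial_s^2-16)\dot v=\mathcal N\,.
\]
Each term of $\mathcal N$ is a smooth function of $e$ times a product of at least three factors $v^{(j_i)}$ with $\sum_i(j_i+1)\leq6$.
In such a product all $j_i$ are at most $3$, and at most one exceeds $1$.
As $v$ and $\dot v$ are bounded, we get
\[
|\mathcal N|\leq C(|v|^2+|\dot v|^2)\,|z|\,,\qquad z=(v,\dot v,\ddot v,\dddot v)\,.
\]
In particular $|v^{(5)}|\leq C|z|$.
On intervals $I$ of length one we have $\|v\|_{C^4(I)}\leq\varepsilon\|v^{(5)}\|_{C^0(I)}+C_\varepsilon\|v\|_{L^2(I)}$, and so
\begin{equation}\label{eq:local}
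\|v\|_{C^5(I)}\leq C\|v\|_{L^2(I)}\,.
\end{equation}

Consequently $f=(\partial_s^2-4)(\partial_s^2-16)v$ tends to zero at infinity. Put $M(s)=\sup_{[s,\infty)}|z|$. From $\dot f=\mathcal N$ we obtain
\[
\sup_{[s,\infty)}|f|\leq\varepsilon(s)M(s)\,,\qquad\varepsilon(s)=C\int_s^\infty|v|^2+|\dot v|^2\longrightarrow0\quad(s\to\infty)\,.
\]
The bounded function $z$ solves a constant coefficient system with eigenvalues $\pm2,\pm4$ and inhomogeneity $f$.
Variation of constants, forward on the stable and backward on the unstable subspace, gives
\[
M(s+T)\leq C\big(e^{-2T}+\varepsilon(s)\big)M(s)\,.
\]
For a suitable fixed $T$ and all large $s$ the right-hand side is at most $e^{-3T/2}M(s)$.
Hence $M(s)\leq Ce^{-3s/2}$, and by \eqref{eq:local} the same bound holds for $v^{(4)}$ and $v^{(5)}$.
The assertion at $+\infty$ follows by differentiating $\dot w=ev$. The other end is symmetric.
\end{proof}

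\section{Expansion at the light cone}\label{sec:cone}
From now on $n=7$. Near $\partial\B^7=S^6$ we use the coordinates $\rho$ and $\omega=y/|y|$, and $\Delta$ denotes the Laplacian of $S^6$.

\begin{lemma}[Obstruction]\label{lem:obstruction}
Let $\varphi$ be a smooth map from an open subset of $S^6$ to $N$.
There is a unique $2$-jet in $\rho$ of an extension $U$ of $\varphi$ with $\T(U)=O(\rho^2)$.
For every smooth extension with this $2$-jet,
\[
\T(U)=\rho^2\Ob(\varphi)+O(\rho^3)\,,
\]
where $\Ob(\varphi)$ depends only on $\varphi$. In local coordinates
\begin{equation}\label{eq:structure}
64\,\Ob(\varphi)=\Delta^3\varphi+\sum c(\omega,\varphi)\,\partial^{j_1}\varphi\cdots\partial^{j_k}\varphi\,,\qquad1\leq j_i\leq5\,,\quad\sum_ij_i\leq6\,,
\end{equation}
where the sum is finite and the coefficients $c$ are smooth.
\end{lemma}
\begin{proof}
In a chart of $N$ with Christoffel symbols $\Gamma$,
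\[
\T(U)=4\rho(1-\rho)\big(U_{\rho\rho}+\Gamma(U)(U_\rho,U_\rho)\big)-(8+6\rho)U_\rho+\frac{\Delta U+\Gamma(U)(\nabla U,\nabla U)}{1-\rho}\,.
\]
Insert the Taylor expansion $U=\sum_j\rho^j\varphi_j$ with $\varphi_0=\varphi$. The coefficient of $\rho^j$ is
\[
4(j+1)(j-2)\varphi_{j+1}+\Delta\varphi_j+\dots\,,
\]
where the omitted terms involve only $\varphi_0,\dots,\varphi_j$.
Give $\partial^k\varphi_i$ the weight $2i+k$.
Each omitted term is a smooth function of $(\omega,\varphi)$ times either a single factor of weight at most $2j$, or at least two factors of positive weight with total weight at most $2j+2$.

The equations for $j=0,1$ determine $\varphi_1=\frac18\Delta\varphi+\dots$ and $\varphi_2=\frac18\Delta\varphi_1+\dots$.
For $j=2$ the coefficient of $\varphi_3$ vanishes, and substituting $\varphi_1$ and $\varphi_2$ gives \eqref{eq:structure}.
By uniqueness the $2$-jets obtained in different charts agree.
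\end{proof}

\begin{lemma}[Invariant boundary maps]\label{lem:axial}
Let $w:\R\to N$ be smooth, and define $\varphi(\omega)=w(s)$ for $\omega_7=\tanh s$. Away from the poles $\omega_7=\pm1$,
\[
64\,\Ob(\varphi)=\cosh^6s\;\EL[w]\,.
\]
\end{lemma}
\begin{proof}
Introduce coordinates by $y_7=\tanh s$ and $|y'|=\sqrt{1-\xi}/\cosh s$, so that $\xi=\rho\cosh^2s$.
To transform $\T$, write the wave operator in the variables $t=\tau\cosh s$, $x_7=\tau\sinh s$, $r=|x'|$. It becomes
\[
-\partial_\tau^2-\tau^{-1}\partial_\tau+\tau^{-2}\partial_s^2+\partial_r^2+5r^{-1}\partial_r\,.
\]
Applying this to $U(x/t)$, which is a function of $s$ and $\xi=1-r^2/\tau^2$, we find
\[
\widetilde\T:=\frac{\T(U)}{\cosh^2s}=4\xi(1-\xi)D_\xi\partial_\xi U-(8+4\xi)\partial_\xi U+D_s\partial_sU\,.
\]
Let $U_1=\partial_\xi U$ and $U_2=D_\xi\partial_\xi U$ at $\xi=0$. By \eqref{eq:commute}, at $\xi=0$,
\[
\widetilde\T=a-8U_1\,,\qquad D_\xi\widetilde\T=-4U_2-(J+4)U_1\,,\qquad D_\xi^2\widetilde\T=-(J+16)U_2+Q(U_1)\,.
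\]
The first two expressions vanish for $U_1=\frac18a$ and $U_2=-\frac1{32}(J+4)a$. The third then equals $\frac1{32}\EL[w]$.
Thus $\widetilde\T=\frac1{64}\xi^2\EL[w]+O(\xi^3)$, which is the claim.
\end{proof}

\begin{theorem}[Approximate profile]\label{thm:approximate}
Let $w$ be a critical spline. Then the map $\varphi$ of Lemma \ref{lem:axial} extends smoothly to $S^6$.
There is an invariant map $U_0\in C^\infty(\overline{\B^7};N)$ with boundary values $\varphi$ and
\begin{equation}\label{eq:approximate}
\T(U_0)=\rho^3f\,,\qquad f\in C^\infty(\overline{\B^7};\R^\ell)\,.
\end{equation}
\end{theorem}
\begin{proof}
A stereographic coordinate $\zeta\in\R^6$ centred at a pole satisfies $|\zeta|=e^{-|s|}$ near that pole.
Lemma \ref{lem:decay} therefore gives $|\partial^j\varphi|\leq C|\zeta|^{3/2-j}$ for $1\leq j\leq6$.
So $\varphi$ is Lipschitz and of class $W^{6,p}$ for $1<p<4/3$.
By Lemmas \ref{lem:variation} and \ref{lem:axial} it solves $\Ob(\varphi)=0$ almost everywhere.

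If a Lipschitz map $\varphi$ lies in $W^{6,p}_{\mathrm{loc}}$, the Gagliardo--Nirenberg inequalities give $\partial^j\varphi\in L^{5p/(j-1)}_{\mathrm{loc}}$ for $2\leq j\leq5$.
Each product in \eqref{eq:structure} has $\sum_i(j_i-1)\leq4$ and thus lies in $L^{5p/4}_{\mathrm{loc}}$.
Elliptic regularity for $\Delta^3$ yields $\varphi\in W^{6,5p/4}_{\mathrm{loc}}$.
After finitely many steps $\varphi\in C^{5,\alpha}$, and Schauder estimates show that $\varphi$ is smooth.

By Whitney's theorem on even functions \cite{Whi43}, $\varphi(\omega)=c(\omega_7)$ for a smooth curve $c:[-1,1]\to N$.
Let $\psi_1=\partial_\rho U$ and $\psi_2=D_\rho\partial_\rho U$ at $\rho=0$ describe the $2$-jet from Lemma \ref{lem:obstruction}.
These are smooth vector fields along $\varphi$, and they are invariant by uniqueness. Set
\[
U_0=\exp_{\varphi(\omega)}\big(\chi(\rho)(\rho\psi_1+\tfrac12\rho^2\psi_2)\big)\quad\text{for }\rho\leq\tfrac14\,,\qquad
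U_0=c(\theta(\rho)\omega_7)\quad\text{for }\rho\geq\tfrac14\,.
\]
Here $\chi$ and $\theta$ are smooth with values in $[0,1]$, $\chi=1$ near $0$, $\chi=0$ and $\theta=1$ near $\frac14$, and $\theta=0$ on $[\frac12,1]$.
Since $\Ob(\varphi)=0$, we obtain \eqref{eq:approximate}.
\end{proof}

\section{Harmonic extension of the boundary map}\label{sec:extension}
Let $U_0$ be an invariant smooth map satisfying \eqref{eq:approximate}.
In the next three lemmas all norms, balls, and integrals refer to $\Hy$. We have
\begin{equation}\label{eq:U0}
\Delta_\Hy U_0=A(U_0)(\mathrm dU_0,\mathrm dU_0)+\rho^4f\,,\qquad|\mathrm dU_0|^2\leq C\rho\,.
\end{equation}
Since $N$ is compact, every normal vector $\nu$ at a point $p\in N$ satisfies
\begin{equation}\label{eq:normal}
|\langle\nu,p'-p\rangle|\leq C|\nu|\,|p'-p|^2\qquad\text{for all }p'\in N\,.
\end{equation}

\begin{lemma}[Existence of a minimizer]\label{lem:minimizer}
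There is an invariant weakly harmonic map $U:\Hy\to N$ with $V=U-U_0\in W^{1,2}(\Hy;\R^\ell)$.
On every invariant compact set it minimizes the Dirichlet energy among invariant maps which agree with it outside that set.
\end{lemma}
\begin{proof}
We minimize
\[
\mathcal H[V]=\int_\Hy|\mathrm dV|^2-2\langle\Delta_\Hy U_0,V\rangle
\]
over the invariant $V\in W^{1,2}(\Hy;\R^\ell)$ for which $U_0+V$ takes values in $N$.
This class contains $0$, is weakly closed, and is uniformly bounded.
By \eqref{eq:U0} and \eqref{eq:normal},
\[
|\langle\Delta_\Hy U_0,V\rangle|\leq C\rho|V|^2+C\rho^4|V|\,.
\]
The set $\{\rho\geq\delta\}$ is compact and $\rho^4\in L^2(\Hy)$.
So the integral of the right-hand side is at most $\int|V|^2+C$, and $\mathcal H$ is coercive by the Poincar\'e inequality.
The same bound shows that, on bounded sets of $W^{1,2}$, the contribution of $\{\rho<\delta\}$ to the second term of $\mathcal H$ tends to zero uniformly as $\delta\to0$.
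That term is therefore weakly continuous on our class, and a minimizer exists.

A compactly supported change of $V$ changes $\mathcal H$ and the Dirichlet energy of $U$ by the same amount. This proves the minimality.
It follows that $\int\langle\mathrm dU,\mathrm d\phi\rangle+\langle A(U)(\mathrm dU,\mathrm dU),\phi\rangle=0$ for invariant test functions $\phi$.
Averaging over $O(6)$ extends this to all test functions.
\end{proof}

\begin{lemma}[Interior regularity]\label{lem:interior}
The map $U$ is smooth in $\Hy$, and $|V|+|\mathrm dU|\to0$ as $\rho\to0$.
\end{lemma}
\begin{proof}
Let $E(p,r)=\int_{B_r(p)}|\mathrm dU|^2$.
By \eqref{eq:U0} and $V\in W^{1,2}$, the quantity $E(p,6)$ is bounded and tends to zero as $\rho(p)\to0$.
We claim that for some $\alpha>0$
\begin{equation}\label{eq:morrey}
r^{-5}E(p,r)\leq Cr^{2\alpha}\qquad\text{for all }p\in\Hy\text{ and }r\leq1\,.
\end{equation}

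First let $p$ lie on the axis $\{y'=0\}$.
For almost every $r\leq6$ the restriction of $U$ to $\partial B_r(p)$ is a locally absolutely continuous curve $c(\vartheta)$ in the polar angle $\vartheta\in(0,\pi)$.
Write $c=\gamma\circ\sigma$, where $\sigma(\vartheta)=\int_{\pi/2}^\vartheta|c'|$ and $\gamma:\R\to N$ is $1$-Lipschitz.
Then $\sigma\in W^{1,2}(\partial B_r(p))$, and its gradient has the same length as the tangential gradient of $U$.
Let $\bar\sigma$ be its mean, and extend it to the ball by $\hat\sigma=\bar\sigma+\frac tr(\sigma-\bar\sigma)$, where $t$ is the distance from $p$.

The first nonzero eigenvalue of $S^6$ is $6$.
In the Euclidean metric the energy of $\hat\sigma$ is therefore at most $\frac r7(1+\frac16)=\frac r6$ times the energy of $\sigma$ on the sphere.
Comparing $U$ with the invariant map $\gamma\circ\hat\sigma$ gives
\[
E(p,r)\leq\tfrac r6(1+Cr^2)\,\partial_rE(p,r)\,,\qquad\text{and hence}\qquad E(p,r)\leq Cr^6\quad\text{for }r\leq6\,.
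\]

Now let $p$ have distance $\delta>0$ from the axis.
For $r\geq\delta/4$ the ball $B_r(p)$ lies in a ball of radius $5r$ centred on the axis, and \eqref{eq:morrey} follows with any $\alpha\leq\frac12$.

For $r\leq r_1=\min(\delta/4,1)$ we pass to the quotient $\Hy/O(6)$.
This is a hyperbolic half-plane, on which the energy carries the weight $\sinh^5$ of the distance to the boundary.
Let $\tilde E(r)$ be the unweighted energy on the disc of radius $r$ about the image of $p$. Fubini's theorem gives
\[
r^{-5}E(p,r)\leq C\tilde E(r)\,,\qquad\tilde E(r_1)\leq Cr_1^{-5}E(p,2r_1)\leq Cr_1\,.
\]
On the disc of radius $r_1$ the weight varies by a bounded factor, so $U$ minimizes the unweighted energy up to a fixed factor.
We now use Morrey's argument \cite{Mor48}.
If $r\tilde E'(r)$ is below a constant $\varepsilon_0(N)$, then the boundary loop is short and can be filled in a chart with energy at most $Cr\tilde E'(r)$.
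Otherwise $\tilde E(r)\leq C\leq C\varepsilon_0^{-1}r\tilde E'(r)$.
In both cases $\tilde E(r)\leq Cr\tilde E'(r)$.
Thus $\tilde E(r)\leq(r/r_1)^{2\alpha}\tilde E(r_1)$ for some $\alpha\in(0,\frac12]$, and \eqref{eq:morrey} is proved.

By \eqref{eq:morrey}, $U$ is H\"older continuous.
Continuous weakly harmonic maps are smooth \cite{Mos05}.
For smooth harmonic maps, smallness of $r^{-5}E(p,r)$ implies $|\mathrm dU|^2(p)\leq Cr^{-7}E(p,r)$ \cite{Sch84}.
Applying this with a fixed small $r$ shows that $|\mathrm dU|$ is bounded and tends to zero as $\rho\to0$.
Finally, $V$ is Lipschitz and square integrable on $\Hy$, so it also tends to zero.
\end{proof}

\begin{lemma}[Decay at the boundary]\label{lem:boundarydecay}
We have $|V|+|\mathrm dV|\leq C\rho^3$.
\end{lemma}
\begin{proof}
The difference $V$ solves
\begin{equation}\label{eq:V}
\Delta_\Hy V=A(U)(\mathrm dU,\mathrm dU)-A(U_0)(\mathrm dU_0,\mathrm dU_0)-\rho^4f\,.
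\end{equation}
In particular $|\Delta_\Hy V|\leq C(|V|+|\mathrm dV|+\rho^4)$.
Since $\rho$ varies by a bounded factor on unit balls, interior estimates turn a bound $|V|\leq C\rho^\beta$ with $\beta\leq4$ into $|\mathrm dV|\leq C\rho^\beta$.

Both second fundamental form terms in \eqref{eq:V} are normal vectors, so \eqref{eq:normal} gives
\[
\Delta_\Hy|V|+q|V|\geq-C_1\rho^4\quad\text{on }\{V\neq0\}\,,\qquad q=C(|\mathrm dU|^2+\rho)\,.
\]
By Lemma \ref{lem:interior}, $q\leq1$ on $\{\rho\leq\rho_0\}$ for small $\rho_0$.
Suppose that $\psi\in W^{1,2}(\Hy)$ is smooth and positive on this set, that $\Delta_\Hy\psi+q\psi\leq-C_1\rho^4$ there, and that $\psi>|V|$ on $\{\rho=\rho_0\}$.
Then $\phi=(|V|-\psi)_+$, extended by zero to $\{\rho>\rho_0\}$, lies in $W^{1,2}(\Hy)$ and satisfies $\Delta_\Hy\phi\geq-\phi$ weakly.
Hence $9\int\phi^2\leq\int|\mathrm d\phi|^2\leq\int\phi^2$, and so $|V|\leq\psi$ on $\{\rho\leq\rho_0\}$.

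By \eqref{eq:powers} we have $\Delta_\Hy\rho^2\leq-8\rho^2$, so we may take $\psi=M\rho^2$ with $M$ large.
This gives $|V|+|\mathrm dV|\leq C\rho^2$ and therefore $q\leq C\rho$. Now \eqref{eq:powers} yields
\[
(\Delta_\Hy+q)(\rho^3-\rho^{7/2})\leq-7\rho^{7/2}+C\rho^4\,.
\]
After decreasing $\rho_0$ we may take $\psi=M(\rho^3-\rho^{7/2})$, which proves the lemma.
\end{proof}

To prove smoothness at the boundary we remove the degeneracy of $L$ by adding variables, as in Weinstein's theory of axially symmetric potentials \cite{Wein53}.

\begin{theorem}[Existence of the extension]\label{thm:extension}
For every invariant smooth map $U_0$ satisfying \eqref{eq:approximate} there is an invariant profile with the same boundary values.
\end{theorem}
\begin{proof}
It suffices to show that $W=\rho^{-3}V$ is smooth on $\overline{\B^7}$.
We regard functions of $y$ as functions on the sphere
\[
S^{14}=\{(y,z)\in\R^7\times\R^8:|y|^2+|z|^2=1\}\,,
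\]
on which $\rho=|z|^2$. Let $\nabla$ be the gradient of $S^{14}$. For functions $F,G$ of $y$,
\[
\langle\nabla F,\nabla G\rangle=h^{ij}\partial_iF\partial_jG\,,\qquad
\Delta_{S^{14}}F=h^{ij}\partial_i\partial_jF-14y^i\partial_iF\,,\qquad
\langle\nabla\rho,\nabla F\rangle=-2\rho\,y^i\partial_iF\,.
\]
Since $L\rho^3=-42\rho^3$ by \eqref{eq:powers}, it follows that
\[
L(\rho^3W)=\rho^3(\Delta_{S^{14}}W-42W)\,.
\]
For the components of $U_0$ and $V$ we compute
\begin{align*}
\langle\nabla U_0^k,\nabla V^l\rangle&=\rho^3\big(\langle\nabla U_0^k,\nabla W^l\rangle-6W^ly^i\partial_iU_0^k\big)\,,\\
\langle\nabla V^k,\nabla V^l\rangle&=\rho^6\langle\nabla W^k,\nabla W^l\rangle+3\rho^5\langle\nabla\rho,\nabla(W^kW^l)\rangle+36\rho^5(1-\rho)W^kW^l\,.
\end{align*}
Extend $A$ smoothly to $\R^\ell$. Then $A(U_0+\rho^3W)-A(U_0)$ is $\rho^3$ times a smooth function of $(y,W)$.
Dividing \eqref{eq:V} by $\rho^4$, we arrive at
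\begin{equation}\label{eq:lifted}
\Delta_{S^{14}}W=\Phi(y,z,W,\nabla W)\qquad\text{on }\{z\neq0\}\,.
\end{equation}
Here $\Phi$ is smooth in all its arguments, including at $z=0$, and $|\Phi|\leq C(1+|\nabla W|+\rho^3|\nabla W|^2)$ for bounded $W$.

By Lemma \ref{lem:boundarydecay}, $|W|\leq C$ and $|\nabla W|\leq C/|z|$. Hence $|\Phi|\leq C(1+|\nabla W|)$.
The set $\{z=0\}$ has codimension $8$.
Cutting off its $\varepsilon$-neighbourhood and letting $\varepsilon\to0$ shows that $W\in W^{1,2}(S^{14})$ and that \eqref{eq:lifted} holds weakly on all of $S^{14}$.
Whenever $\nabla W\in L^p$, the equation gives $W\in W^{2,p}$.
Iterating with the Sobolev embedding yields $W\in C^{1,\alpha}$, and Schauder estimates give $W\in C^\infty(S^{14})$.

Near $\{z=0\}$ the pair $(\omega,z)$ is a system of coordinates, in which $W$ is radial in $z$.
By Whitney's theorem \cite{Whi43}, applied with the parameter $\omega$, $W$ is a smooth function of $(\omega,|z|^2)=(\omega,\rho)$ up to $\rho=0$.
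\end{proof}

\begin{theorem}[Existence of profiles]\label{thm:main}
A closed Riemannian manifold $N$ admits a nonconstant invariant profile $U:\overline{\B^7}\to N$ if and only if $\E_3[w]<0$ for some admissible curve $w$.
This holds in particular if $N$ has conjugate points.
\end{theorem}
\begin{proof}
If $\E_3$ takes a negative value, Theorems \ref{thm:spline}, \ref{thm:approximate}, and \ref{thm:extension} produce an invariant profile with nonconstant boundary values.
The last assertion then follows from Lemma \ref{lem:negative}.

Conversely, let $U$ be a nonconstant invariant profile.
Its boundary values are given by a curve $w(s)=c(\tanh s)$ with $c$ smooth on $[-1,1]$, so all derivatives of $w$ decay exponentially.
Lemmas \ref{lem:obstruction} and \ref{lem:axial} give $\EL[w]=0$.
Apply Lemma \ref{lem:variation} to $w(s+\eta s\chi(s/T))$, with $\chi$ a cutoff equal to $1$ near $0$, and let $T\to\infty$.
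This yields $\K[w]=0$, and hence $\E_3[w]<0$ unless $w$ is constant.

If $w$ were equal to a constant $p$, then $U=p+O(\rho^3)$ by the uniqueness in Lemma \ref{lem:obstruction}, and $U$ would have finite energy on $\Hy$.
But harmonic maps of finite energy on a hyperbolic space of dimension at least three are constant \cite{Sea82}.
\end{proof}

\begin{remark}[The role of dimension seven]
For $n=5$ the computation in Lemma \ref{lem:axial} leads to $(J+4)a=0$, the Euler--Lagrange equation of $\E_2+4\E_1$.
This energy increases strictly under $w\mapsto w^\lambda$ on nonconstant curves, so the construction fails.
Seven is the first odd dimension in which curvature enters the energy.
\end{remark}

\section{Applications}\label{sec:applications}

\begin{theorem}[Finite-time blow-up]\label{thm:blowup}
Let $N$ be a closed Riemannian manifold with conjugate points, and let $n\geq7$.
There are smooth initial data for \eqref{eq:WM}, constant and at rest outside a compact set and of arbitrarily small energy, whose smooth solution has finite lifespan.
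In a backward light cone the solution is self-similar with a nonconstant smooth profile.
\end{theorem}
\begin{proof}
Theorem \ref{thm:main} gives a nonconstant profile on $\overline{\B^7}$.
Composing it with the projection $\R^n\to\R^7$ yields a nonconstant profile $U$ on $\overline{\B^n}$.
Extend $U$ to a smooth map from a slightly larger open ball into $N$.
Let $\chi$ be a cutoff supported in that ball, with $0\leq\chi\leq1$ and $\chi=1$ on $\overline{\B^n}$, and set
\[
u(0,x)=U(\chi(x)x)\,,\qquad\partial_tu(0,x)=\chi(x)\,(y^i\partial_iU)(\chi(x)x)\,.
\]
Smooth wave maps are determined in a backward light cone by their data on its base \cite{SS98}.
So, as long as it exists, the solution equals $U(x/(1-t))$ for $|x|\leq1-t$.
This map is discontinuous at the vertex, and hence the lifespan is at most $1$.
The rescaling $u(t/\lambda,x/\lambda)$ multiplies the energy by $\lambda^{n-2}$, which can be made arbitrarily small.
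\end{proof}

\begin{corollary}[Globally regular targets]\label{cor:classification}
Let $N$ be a closed Riemannian manifold and $n\geq7$.
\begin{enumerate}
\item[(i)] If the universal cover of $N$ is not diffeomorphic to $\R^m$, then $N$ is not globally regular in dimension $n$.
This applies to every metric on a non-aspherical manifold, and in particular on a simply connected one.
\item[(ii)] If $N$ is a torus, or if its total scalar curvature is nonnegative, then $N$ is globally regular in dimension $n$ if and only if it is flat.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{thm:blowup} a globally regular target has no conjugate points.
Its exponential maps are then coverings, which proves (i).

A torus without conjugate points is flat, by Hopf \cite{Hop48} for $m=2$ and by Burago and Ivanov \cite{BI94} in general.
By Green \cite{Gre58}, a closed manifold without conjugate points has nonpositive total scalar curvature, with equality only if it is flat.
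Conversely, for flat $N$ the lift of \eqref{eq:WM} to the universal cover is the linear wave equation.
\end{proof}

\begin{remark}[Targets without harmonic spheres]
A two-torus contains no nonconstant harmonic two-sphere, whatever its metric. By \cite{ST10} it is globally regular in dimension two.
Corollary \ref{cor:classification} shows that every non-flat metric on it, however close to a flat one, admits self-similar blow-up in dimension seven.
\end{remark}

\begin{thebibliography}{GJMS92}

\bibitem[B\'er13]{Ber13}
V.~B\'erard. Les applications conforme-harmoniques. {\em Canad. J. Math.}, 65:266--298, 2013.

\bibitem[BL83]{BL83}
H.~Berestycki and P.-L. Lions. Nonlinear scalar field equations, I. {\em Arch. Rational Mech. Anal.}, 82:313--345, 1983.

\bibitem[BB15]{BB15}
P.~Bizo\'n and P.~Biernat. Generic self-similar blowup for equivariant wave maps and Yang--Mills fields in higher dimensions. {\em Comm. Math. Phys.}, 338:1443--1450, 2015.

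\bibitem[BI94]{BI94}
D.~Burago and S.~Ivanov. Riemannian tori without conjugate points are flat. {\em Geom. Funct. Anal.}, 4:259--269, 1994.

\bibitem[CST98]{CST98}
T.~Cazenave, J.~Shatah, and A.~S. Tahvildar-Zadeh. Harmonic maps of the hyperbolic space and development of singularities in wave maps and Yang--Mills fields. {\em Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, 68:315--349, 1998.

\bibitem[Col26]{Col26}
M.~J. Colbrook. Harmonic spheres and singularities of critical wave maps. arXiv:2612.25611, 2026.

\bibitem[DG19]{DG19}
R.~Donninger and I.~Glogi\'c. On the existence and stability of blowup for wave maps into a negatively curved target. {\em Anal. PDE}, 12:389--416, 2019.

\bibitem[Ger09]{Ger09}
P.~Germain. On the existence of smooth self-similar blowup profiles for the wave map equation. {\em Comm. Pure Appl. Math.}, 62:706--728, 2009.

\bibitem[GJMS92]{GJMS92}
C.~R. Graham, R.~Jenne, L.~J. Mason, and G.~A.~J. Sparling. Conformally invariant powers of the Laplacian, I: Existence. {\em J. London Math. Soc.}, 46:557--565, 1992.

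\bibitem[Gre58]{Gre58}
L.~W. Green. A theorem of E. Hopf. {\em Michigan Math. J.}, 5:31--34, 1958.

\bibitem[HRW19]{HRW19}
B.~Heeren, M.~Rumpf, and B.~Wirth. Variational time discretization of Riemannian splines. {\em IMA J. Numer. Anal.}, 39:61--104, 2019.

\bibitem[Hop48]{Hop48}
E.~Hopf. Closed surfaces without conjugate points. {\em Proc. Nat. Acad. Sci. USA}, 34:47--51, 1948.

\bibitem[Lio84]{Lio84}
P.-L. Lions. The concentration-compactness principle in the calculus of variations. The locally compact case, part 1. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 1:109--145, 1984.

\bibitem[Mor48]{Mor48}
C.~B. Morrey. The problem of Plateau on a Riemannian manifold. {\em Ann. of Math.}, 49:807--851, 1948.

\bibitem[Mos05]{Mos05}
R.~Moser. {\em Partial Regularity for Harmonic Maps and Related Problems}. World Scientific, 2005.

\bibitem[NHP89]{NHP89}
L.~Noakes, G.~Heinzinger, and B.~Paden. Cubic splines on curved spaces. {\em IMA J. Math. Control Inform.}, 6:465--473, 1989.

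\bibitem[Sch84]{Sch84}
R.~Schoen. Analytic aspects of the harmonic map problem. In {\em Seminar on Nonlinear Partial Differential Equations}, pages 321--358. Springer, 1984.

\bibitem[Sea82]{Sea82}
H.~C.~J. Sealey. Some conditions ensuring the vanishing of harmonic differential forms with applications to harmonic maps and Yang--Mills theory. {\em Math. Proc. Cambridge Philos. Soc.}, 91:441--452, 1982.

\bibitem[Sha88]{Sha88}
J.~Shatah. Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model. {\em Comm. Pure Appl. Math.}, 41:459--469, 1988.

\bibitem[SS98]{SS98}
J.~Shatah and M.~Struwe. {\em Geometric Wave Equations}. Courant Lecture Notes in Mathematics 2, 1998.

\bibitem[ST10]{ST10}
J.~Sterbenz and D.~Tataru. Regularity of wave-maps in dimension $2+1$. {\em Comm. Math. Phys.}, 298:231--264, 2010.

\bibitem[Wei26]{Wei26}
X.~Wei. Finite-time blowup for six-dimensional wave maps into a negatively curved target. arXiv:2611.35933, 2026.

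\bibitem[Wein53]{Wein53}
A.~Weinstein. Generalized axially symmetric potential theory. {\em Bull. Amer. Math. Soc.}, 59:20--38, 1953.

\bibitem[Whi43]{Whi43}
H.~Whitney. Differentiable even functions. {\em Duke Math. J.}, 10:159--160, 1943.

\end{thebibliography}

\end{document}
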